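\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FT}{\mathfrak{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dbar}{\bar\partial}

\title[Superpotentials of blowups without positivity]{SYZ superpotentials of blowups of toric varieties without positivity assumptions}
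\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $H$ be a nearly tropical hypersurface in a toric variety $V$. Abouzaid, Auroux and Katzarkov determined the SYZ mirror of the blowup of $V\times\C$ along $H\times 0$ under a positivity assumption, which for projective $V$ forces $H$ to be Fano. We remove this assumption. The torus fibers over the chambers of their fibration are always weakly unobstructed, and their potential is a single explicit series on the mirror, obtained from a hypergeometric series by solving a Hamilton--Jacobi equation. For Calabi--Yau hypersurfaces we give a closed formula. The method also computes the disc potential of every smooth projective toric variety.
\end{abstract}
\maketitle

\section{Introduction}

In the Strominger--Yau--Zaslow (SYZ) picture, the mirror of a K\"ahler manifold is built from a Lagrangian torus fibration on the complement of an anticanonical divisor. Its points are fibers with rank one local systems, and its superpotential counts holomorphic discs of Maslov index $2$. A hypersurface $H$ in a toric variety $V$ need not carry such a fibration. Abouzaid, Auroux and Katzarkov \cite{AAK} therefore replaced it by the blowup $X$ of $V\times\C$ along $H\times0$. They constructed a fibration on an anticanonical complement $X^0\subset X$, and identified the mirror of $X^0$ with an open subset $Y^0$ of a toric Calabi--Yau variety $Y$. Their main result \cite[Theorem 1.5]{AAK} says that the superpotential of $X$ is an explicit function $W_0=w_0+\dots+w_r$, provided that
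\begin{equation}\label{eq:pos}
c_1(V)\cdot C>\max(0,H\cdot C)\quad\text{for every rational curve }C\subset V.
\end{equation}

When $V$ is projective, \eqref{eq:pos} excludes hypersurfaces which are Calabi--Yau or of general type. If the inequality holds weakly, each $w_i$ gets multiplied by a constant \cite[Remark 6.3]{AAK}, which is left undetermined there. Beyond that case $X$ contains stable discs of arbitrarily negative Maslov index, and it is not even clear that the fibers are weakly unobstructed. Auroux \cite{Au23} showed on another blowup that discs of negative index can make wall-crossing inconsistent, and pointed out that the construction of \cite{AAK} might need to be modified.

The enumerative difficulty is already present for toric manifolds. Their fibers are weakly unobstructed by work of Fukaya, Oh, Ohta and Ono \cite{FOOOtoric}. The potential was computed by Cho and Oh \cite{CO} in the Fano case, and by Chan, Lau, Leung and Tseng \cite{CLLT} when $c_1$ is nef. The other computations known to us concern particular examples, such as Hirzebruch surfaces \cite{Au09,Jing}, or use tropical counts \cite{BGL}.

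In this paper we compute the superpotential of $X$ with no condition on rational curves.

\subsection{Statement of the results}
We keep the setting of \cite{AAK}, recalled in \S\ref{ss:setting}. Let $D_1,\dots,D_r$ be the toric divisor classes of $V$. To the ring they generate, adjoin a class $D_0$ with $D_0(D_0+H)=0$. For $k\in\Z$ put $(a)_k=\prod_{l\le k}(a+l\hbar)/\prod_{l\le0}(a+l\hbar)$. Consider the series
\begin{equation}\label{eq:I}
I=\sum_{d,j}q^dt^j\,\frac{(H)_{H\cdot d}}{(H+D_0)_j\,(-D_0)_{-d_0}\prod_{i=0}^r(D_i)_{d_i}},
\end{equation}
expanded in powers of $\hbar^{-1}$. Here $d$ runs over the integral classes in the Mori cone of $V$, $j\ge0$, $d_0=j-H\cdot d$, and $d_i=D_i\cdot d$ for $i\ge1$. Define derivations $\theta_0,\dots,\theta_r$ by $\theta_i(q^dt^j)=d_i\,q^dt^j$ and $\theta_iw_k=\delta_{ik}w_k$, and set $\nabla_i=D_i+\hbar\theta_i$.

There are polynomials $\Phi_{d,j}$, for $(d,j)\neq0$, such that
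\begin{equation}\label{eq:Phi}
e^{\Phi/\hbar}I=1+O(\hbar^{-2}),\qquad\text{where }\ \Phi=\sum q^dt^j\,\Phi_{d,j}(\nabla_0,\dots,\nabla_r,\hbar).
\end{equation}
Indeed, the coefficient of $q^dt^j$ in $e^{\Phi/\hbar}I$ is $\Phi_{d,j}(D,\hbar)/\hbar$ plus an expression $F$ involving only lower terms of $\Phi$. We take for $\Phi_{d,j}$ a homogeneous polynomial representing the part of $-\hbar F$ which is polynomial in $\hbar$. The zero class is represented by $0$.

\begin{definition}\label{def:W}
The {\em corrected superpotential} is $W=W_1$, where
\begin{equation}\label{eq:HJ}
\frac{\partial W_\rho}{\partial\rho}=\sum q^dt^j\,\Phi_{d,j}(\theta_0W_\rho,\dots,\theta_rW_\rho,0),\qquad W_0=w_0+\dots+w_r.
\end{equation}
We view it as a function on $Y$ by setting $t=T^\epsilon$ and $q^d=T^{\omega_V\cdot d-\epsilon H\cdot d}$, where $T$ is the Novikov parameter and $\epsilon$ is the size of the blowup.
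\end{definition}

Give degree $1$ to $D_i,\hbar,t,w_i$ and degree $(c_1(V)-H)\cdot d$ to $q^d$. Then $I$ has degree $0$, while $\Phi$ and $W$ have degree $1$. So the coefficient of $q^d$ in $W$ is a homogeneous polynomial of degree $1+(K_V+H)\cdot d$ in $t,w_0,\dots,w_r$. Hence $W$ converges wherever all the $w_i$ have nonnegative valuation. This region contains the charts $U_\alpha^\vee\subset Y^0$ dual to the chambers $U_\alpha$ of the fibration.

\begin{theorem}\label{thm:main}
Let $H\subset V$ be any smooth nearly tropical hypersurface, and let $L$ be a fiber over a chamber $U_\alpha$. There is an odd cochain $b(\nabla)$ of positive valuation, depending analytically on the unitary local system $\nabla$, such that in the Fukaya algebra of $(L,\nabla)$ in $X$,
\[
\sum_{k\ge0}\m_k\bigl(b(\nabla),\dots,b(\nabla)\bigr)=W(L,\nabla)\,e_L .
\]
If \eqref{eq:pos} holds, then $b=0$ and $W=W_0$.
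\end{theorem}

Thus the objects of the Fukaya category of $X^0$ from which $Y^0$ is built deform to weakly unobstructed objects in $X$ with potential $W$. In this sense $(Y^0,W)$ is SYZ mirror to $X$; compare \cite[Definition 1.2]{AAK}.

\begin{remark}
The space $Y^0$ is glued using Floer theory in $X^0$, as that definition prescribes. When there are discs of negative index, we make no claim about continuation maps between different chambers in $X$ itself. In that case $W$ and $b$ may also depend on the representatives $\Phi_{d,j}$; the theorem holds for every choice.
\end{remark}

In the borderline case no cochain is needed, and we find the constants of \cite[Remark 6.3]{AAK}. With $d_0=-H\cdot d$, put
\[
g_i(q)=\sum_d\frac{(-1)^{d_i}(-d_i-1)!}{\prod_{k\ne i}d_k!}\,q^d\qquad(0\le i\le r),
\]
summing over those $d$ with $d_0+\dots+d_r=0$, $d_i<0$, and $d_k\ge0$ for $k\neq i$.

\begin{theorem}\label{thm:CY}
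Assume $c_1(V)\cdot C\ge\max(0,H\cdot C)$ for every rational curve $C$. Then the SYZ mirror of $X$ is $Y^0$ with superpotential
\[
\sum_{i=0}^re^{g_i(\check q)}\,w_i,\qquad\text{where}\quad\check q^{\,d}=q^d\exp\Bigl(\sum_{i=0}^rd_i\,g_i(\check q)\Bigr).
\]
\end{theorem}

The proof also extends the main formula of \cite{CLLT} to arbitrary $c_1$.

\begin{theorem}\label{thm:toric}
Let $V$ be any smooth projective toric variety. Define $\Phi$ as in \eqref{eq:Phi} from the series $\sum_dq^d/\prod_{i=1}^r(D_i)_{d_i}$, working in torus-equivariant cohomology. The potential of a toric fiber, defined by torus-invariant perturbations, is the time one solution of the corresponding equation \eqref{eq:HJ} with initial value $w_1+\dots+w_r$. Here the $w_i$ are the weights of the basic discs, and $q^d=T^{\omega_V\cdot d}$.
\end{theorem}

\subsection{A reader's guide}
Section \ref{s:review} lists the results we quote, and Section \ref{s:notations} realizes $X$ as a hypersurface in a toric manifold $Z$. In Section \ref{s:model} we replace discs in $X$ by discs in $Z$ with an additional obstruction bundle, and deform the equation of $H$ to a monomial. This combines Kontsevich's Euler class description of curves in a hypersurface with the idea of computing potentials by toric degeneration \cite{NNU}.

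The main step is Section \ref{s:count}, which expresses the disc counts through closed invariants. It is an open analogue of Givental's graph space argument \cite{Gi}. Parametrized discs were used, in a conjectural degeneration formula, by Gonz\'alez and Iritani \cite{GI}. The transform that appears is a twisted form of Iritani's discrete Fourier transform, which is known to send the toric $I$-function to the exponential of the Hori--Vafa potential \cite{Ir}. The new point is its relation to disc counts. The theorems are proved in Section \ref{s:proof}, and Section \ref{s:examples} contains examples.

\section{Review of Floer theory and the mirror theorem}\label{s:review}

\subsection{Moduli of discs}
As in \cite{AAK}, we use the de Rham model of \cite{Fu}. Let $\M_{k+1}(\beta)$ be the space of stable discs in the class $\beta$ with one output marked point, the {\em root}, and $k$ inputs. We use the following parts of the theory of Kuranishi structures \cite{Fu,FOOOconstr,FOOOkur}.

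\begin{enumerate}
\item[(K1)] These spaces have oriented Kuranishi structures with corners. Evaluation $\ev_0$ at the root is submersive, and the boundary faces are the usual fiber products. The charts consist of maps with $\dbar u\in E_u$, where $E_u$ is obtained by parallel transport from finitely many reference curves. It is chosen separately on each disc component (together with its spheres), and does not depend on the inputs. The same holds in one-parameter families with prescribed ends. For a toric fiber the choices can be made torus-invariant \cite[\S4.3]{FOOOmirror}.
\item[(K2)] After attaching collars, sections of affine bundles which are given on the boundary, compatibly at the corners, extend to the interior. So do transverse continuous families of perturbations. Integration along fibers then satisfies the Stokes and composition formulas.
\item[(K3)] A system of Kuranishi spaces with this boundary structure, with perturbations pulled back under the maps forgetting inputs, defines a unital filtered $A_\infty$-structure on differential forms. A one-parameter family of systems defines a unital $A_\infty$-isomorphism.
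\end{enumerate}
As usual, choices are made up to a finite energy level, and one passes to the limit as in \cite{Fu}. We need invariant choices only for free torus actions.

\subsection{The mirror theorem}\label{ss:mirror}
Let $Z$ be a smooth semi-projective toric variety, with compact torus $\TT$ and equivariant divisor classes $D_j$. Let $\LL$ be a nef equivariant line bundle with class $H$. Write $z^d$ for the Novikov monomials, and put $d_j=D_j\cdot d$, $\theta_jz^d=d_jz^d$ and $\nabla_j=D_j+\hbar\theta_j$. Let $F_d\to\overline\M_{0,1}(Z,d)$ be the bundle of sections of $\LL$ along the curve which vanish at the marked point. Set
\[
I^\TT=\sum_dz^d\frac{(H)_{H\cdot d}}{\prod_j(D_j)_{d_j}},\qquad
J=1+\sum_{d\ne0}z^d\,\ev_*\frac{e(F_d)\cap[\overline\M_{0,1}(Z,d)]^{vir}}{\hbar(\hbar-\psi)} .
\]
For $\tau\in H^*_\TT(Z)$, the $\LL$-twisted quantum product $*_\tau$ has a fundamental solution $S_\tau=\mathrm{id}+O(\hbar^{-1})$. It satisfies
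\[
\hbar\partial_aS_\tau=S_\tau\circ(a*_\tau),\qquad
\nabla_jS_\tau=S_\tau\circ(D_j*_\tau),\qquad
S_\tau1=1+\tau/\hbar+O(\hbar^{-2}),
\]
and $S_01=J$. The toric mirror theorem \cite{Gi,CCIT} and the quantum Lefschetz theorem \cite{CG} require no condition on $c_1$. They state that $I^\TT$ has the form
\begin{equation}\label{eq:cone}
S_\tau v,\qquad\tau\in H_\TT^*(Z)[[z]],\quad v\in H^*_\TT(Z)[\hbar][[z]],\quad(\tau,v)|_{z=0}=(0,1).
\end{equation}
Call an operator $\sum_{d\ne0}z^d\Phi_d(\nabla,\hbar)$ with polynomial $\Phi_d$ {\em admissible}. The following observation goes back to \cite{CG}.

\begin{lemma}\label{l:cone}
If a series of the form $1+O(\hbar^{-2})$ is obtained from $I^\TT$ by applying finitely many operators $e^{\Phi/\hbar}$ with $\Phi$ admissible, then it equals $J$.
\end{lemma}
\begin{proof}
We have $\nabla_j(S_\tau v)=S_\tau((D_j+\theta_j\tau)*_\tau v+\hbar\theta_jv)$. Hence $\Phi(S_\tau v)=S_\tau v'$, with $v'$ polynomial in $\hbar$ and vanishing at $z=0$. The flow of $\Phi/\hbar$ thus becomes $\dot\tau*_\tau v+\hbar\dot v=v'$. This can be solved order by order, since $v|_{\hbar=0}$ is invertible. So the flow preserves the form \eqref{eq:cone}. Finally, $S_\tau v=1+O(\hbar^{-2})$ forces first $v=1$ and then $\tau=0$.
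\end{proof}

\section{Notations and constructions}\label{s:notations}

\subsection{The blowup and its chambers}\label{ss:setting}
The smooth toric variety $V$ has dimension $n$ and moment polyhedron $\{\langle\sigma_i,\cdot\rangle+\varpi_i\ge0,\ 1\le i\le r\}$. The hypersurface $H$ is the zero set of a section $f=\sum_{\alpha\in A}c_\alpha\mathbf x^\alpha$ of a nef line bundle $\LL$. As in \cite[\S3.1]{AAK}, $H$ is taken sufficiently close to the tropical limit. We understand this to include that the chamber $U_\alpha$ contains a point where the term $c_\alpha\mathbf x^\alpha$ exceeds in absolute value the sum of the absolute values of the others.

Fix $\alpha$ and a fiber $L$ over $U_\alpha$. It is the lift of a product torus $L'\times\{|y|=r_0\}\subset V\times\C$, where $L'$ is disjoint from $H$. Let $a_i\ge0$ be the vanishing order of the section $\mathbf x^\alpha$ along the $i$-th toric divisor. The chart $U_\alpha^\vee$ has coordinates $(\mathbf v_\alpha,w_0)$, in which
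\begin{equation}\label{eq:wi}
w_i=T^{\varpi_i}\mathbf v_\alpha^{\sigma_i}\,(1+T^{-\epsilon}w_0)^{a_i}\qquad(1\le i\le r).
\end{equation}
The coordinate $w_0$ and the monomials in the expansion of \eqref{eq:wi} are weights of holomorphic discs \cite[Lemmas 5.5 and 5.6]{AAK}.

\subsection{The ambient toric manifold}
Let $Z$ be the blowup of the total space of $\LL\oplus\O$ along the zero section, and let $(\zeta,y)$ be the fiber coordinates. Then
\[
X=\{\zeta=f\}\subset Z.
\]
The toric divisors of $Z$ are the pullbacks $D_1,\dots,D_r$, the exceptional divisor $D_e$, and the proper transforms $D_0$ of $\{y=0\}$ and $D_h$ of $\{\zeta=0\}$. We linearize $\LL$ so that $\mathbf x^\alpha$ is invariant; thus $H=\sum a_iD_i$ equivariantly. Nonequivariantly, $D_e=-D_0$ and $D_h=H+D_0$.

The compact invariant curves of $Z$ lie in the $\PP^1$-bundle $D_e\to V$. They are fibers, whose class we denote by $t$, curves of class $q^d$ in the section $D_e\cap D_0$, and curves of class $q^dt^{H\cdot d}$ in the section $D_e\cap D_h$. Hence \eqref{eq:I} is the nonequivariant limit of $I^\TT$.

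The class $\beta$ of a disc with boundary on a toric fiber of $Z$ is determined by the numbers $\beta_j=\beta\cdot D_j$. Put
\[
\Gamma=\{\beta\mid\beta_h+\beta_e=H\cdot\beta\},\qquad m(\beta)=\beta_0+\beta_1+\dots+\beta_r .
\]
A disc in $(X,L)$ has a class in $\Gamma$. Its Maslov index is $2m(\beta)$ and its weight is
\begin{equation}\label{eq:weight}
z^\beta=T^{-\epsilon\beta_e}\,w_0^{\beta_0+\beta_e}\prod_{i=1}^r(T^{\varpi_i}\mathbf v_\alpha^{\sigma_i})^{\beta_i}.
\end{equation}
Let $Q\subset\Gamma$ be the monoid generated by the classes $q^dt^j$ and by $\Gamma_+=\{\beta\in\Gamma\mid\beta_j\ge0\ \forall j\}$. The monoid $\Gamma_+$ is generated by the classes of $w_0$ and of the monomials in \eqref{eq:wi}. So $Q$ is finitely generated by classes of positive area. We may therefore work over $\R[[Q]]$, with maximal ideal $\mathfrak n$, and substitute \eqref{eq:weight} at the end. The derivations $\theta_jz^\beta=\beta_jz^\beta$, for $0\le j\le r$, act on $q,t,w_i$ as in the introduction.

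\subsection{A path of tori}\label{ss:path}
There is a path of sections $f_s$ of $\LL$, nowhere zero on $L'$, with $f_1=f$ and $f_0=\mathbf x^\alpha$. Indeed, first translate $f$ by the real torus, which amounts to moving $L'$ inside the chamber, until the term $c_\alpha\mathbf x^\alpha$ dominates on $L'$. Then scale the other terms to zero, and move the remaining coefficient to $1$. Put
\[
\hat L_s=\{\mathbf x\in L',\ |y|=r_0,\ |\zeta/f_s|=1\}\subset Z .
\]
Then $\hat L_0$ is a toric fiber and $L=\hat L_1\cap X$.

Since $Z$ is proper over an affine variety, the maximum principle keeps all stable discs bounded by these tori in a compact set. Choose Hermitian metrics on $\LL$ with $|f_s|_s=1$ near $L'$. For small $\eta>0$, consider $\omega_{V\times\C}+\eta\,dd^c|\zeta|_s^2$ plus a small blowup term supported near $D_e$. This form is K\"ahler near that compact set and vanishes on $\hat L_s$. So Gromov compactness and (K1) apply to the family $(Z,\hat L_s)$.

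\section{From the blowup to a toric model}\label{s:model}

For a stable disc $u:\Sigma\to Z$ bounded by $\hat L_s$, consider
\[
\E_u=\O(\Sigma,u^*\LL)\big/(\zeta\circ u)\,\O(\Sigma).
\]
Here sections are holomorphic and smooth up to the boundary, with no boundary condition. Each disc component contributes the number of zeros of $\zeta\circ u$ to the dimension. Each tree of spheres contributes its $\LL$-degree, since $\LL$ is nef. So $\dim_\C\E_u=\beta_h+\beta_e$.

\begin{lemma}\label{l:twist}
The spaces $\E_u$ and the elements $[f_s\circ u]$ extend to complex vector bundles with sections over the Kuranishi charts, independent of the inputs. On each boundary face they are the direct sums of those of the two factors, compatibly at the corners. For $s=0$ they can be taken $\TT$-equivariant.
\end{lemma}
\begin{proof}
A $\TT$-invariant Chern connection makes $u^*\LL$ holomorphic for every $u$ in a chart. For $\varphi=\zeta$ and $\varphi=f_s$ we will choose a right inverse $R^\varphi_u$ of $\dbar$ on $u^*\LL$, with values in sections vanishing at the root. We then put
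\[
\tilde\varphi=\varphi\circ u-R^\varphi_u\dbar(\varphi\circ u).
\]
This section is holomorphic, and equals $\varphi\circ u$ when $u$ is holomorphic. After shrinking the charts, it has no zeros on $\partial\Sigma$.

Such right inverses exist locally in $u$. Indeed, the boundary condition $i\R\zeta$ has nonnegative Maslov index on each disc component, and $\LL$ has nonnegative degree on each sphere. So $\dbar$ is onto, even on sections which satisfy this condition and vanish at the root. The right inverses form an affine space.

On a face, let $u=(u',u'')$, with the root of $u''$ attached to $u'$ at a point $p$. There we prescribe
\begin{equation}\label{eq:R}
R^\varphi_u(\eta',\eta'')=\Bigl(R^\varphi_{u'}\eta',\ R^\varphi_{u''}\eta''+\frac{(R^\varphi_{u'}\eta')(p)}{\varphi(u(p))}\,\tilde\varphi''\Bigr).
\end{equation}
It follows that $\tilde\varphi=(\tilde\varphi',\mu_\varphi\tilde\varphi'')$, where $\mu_\varphi=\tilde\varphi'(p)/\varphi(u(p))$. Substituting this identity back shows that the rule \eqref{eq:R} is associative. So the prescriptions agree at the corners, and by (K2) we can choose $R^\varphi$ on $\M_1(\beta)$ by induction on $\beta$. For $s=0$ we do so modulo the free action of $\TT$, under which $f_0$ is invariant and $\zeta$ is multiplied by a character.

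Now set $\E_u=\O(\Sigma,u^*\LL)/\tilde\zeta\,\O(\Sigma)$, with section $[\tilde f_s]$. The natural map
\begin{equation}\label{eq:real}
H^0(\Sigma;u^*\LL,i\R\tilde\zeta)\big/i\R\tilde\zeta\longrightarrow\E_u
\end{equation}
is injective, because a holomorphic function with imaginary boundary values is constant. By dimension it is an isomorphism, so $\E$ is a smooth bundle. On a face, $[\sigma]\mapsto([\sigma'],\mu_{f_s}^{-1}[\sigma''])$ is an isomorphism $\E_u\to\E_{u'}\oplus\E_{u''}$ which matches the sections. These isomorphisms are associative, since the factors $\mu_{f_s}$ multiply along chains of components.
\end{proof}

For $\beta\in\Gamma$, add $\E$ to the obstruction bundle and $[\tilde f_s]$ to the Kuranishi map. We call the result the {\em twisted} moduli space. On its zero set, $f_s\circ u=g\cdot(\zeta\circ u)$ with $g$ holomorphic and $|g|=1$ on $\partial\Sigma$. The total winding number of $g$ is $H\cdot\beta-\beta_h-\beta_e=0$, so $g$ is constant. Hence the class of every component of $u$ lies in $Q$.

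By Lemma \ref{l:twist}, the twisted spaces have the boundary structure required in (K3). We obtain isomorphic unital $A_\infty$-algebras $\mathcal A_s=\Omega^*(\hat L_s)\,\hat\otimes\,\R[[Q]]$, graded by $\deg z^\beta=2m(\beta)$.

\begin{proposition}\label{p:restrict}
For suitable choices, restriction of forms from $\hat L_1$ to $L$ is a strict unital homomorphism from $\mathcal A_1$ to the Fukaya algebra of $L$ in $X$.
\end{proposition}
\begin{proof}
A twisted disc has its root in $L$ exactly when $g=1$, that is, when it is a stable disc in $(X,L)$. Near such discs we use only reference curves in $X$, with obstruction spaces tangent to $X$ and satisfying (K1) for $(X,L)$. We transport these using a metric for which $X$ is totally geodesic and a complex connection preserving $TX$. Along $u$, the derivative of $f-\zeta$ gives an exact sequence of boundary problems
\[
0\to(TX,TL)\to(TZ,T\hat L_1)\to(\LL,i\R\zeta)\to0 .
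\]
The last one is unobstructed. So the same obstruction spaces define a chart $U$ for $(Z,\hat L_1)$. It contains the chart $U_X$ for $(X,L)$, with normal space $H^0(\Sigma;u^*\LL,i\R\zeta)$ at a holomorphic point $u$.

Choose $R^\zeta=R^f$ on $U_X$, a condition preserved by \eqref{eq:R}. Then the section $[\tilde f]=[\tilde f-\tilde\zeta]$ vanishes on $U_X$. At a holomorphic point, its normal derivative is the map inducing \eqref{eq:real}. The kernel $i\R\zeta$ of that map is detected by $\arg(\zeta/f)$ at the root. Thus, near the zero set, the equations $[\tilde f]=0$ and $\ev_0\in L$ cut out $U_X$ transversely.

The orientations agree for the standard spin structures. Indeed, the last boundary problem is oriented by pinching off its Chern number into a sphere \cite[\S8.1]{FOOObook}, which gives the product of $i\R\zeta$ and the complex space $\E_u$.

Now choose perturbations for $(X,L)$. Extend them inductively to the twisted spaces, leaving the $\E$-component unperturbed near $U_X$. The part of each perturbed zero set lying over $L$ is then the perturbed zero set for $(X,L)$, and all its inputs evaluate into $L$. The claim follows because integration along the fibers of $\ev_0$ commutes with restriction to $L$.
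\end{proof}

For $s=0$, let $\bar\M(\beta)$ be the quotient of the twisted space $\M_1(\beta)$ by $\TT$. It has dimension $2m(\beta)-2$. Following \cite{FOOOtoric}, we use perturbations pulled back from these quotients. Put $n_\beta=\int_{\bar\M(\beta)}1$, which vanishes unless $m(\beta)=1$, and
\[
W^\alpha=\sum_\beta n_\beta z^\beta .
\]
Since $\M_1(\beta)=\hat L_0\times\bar\M(\beta)$, the curvature of $\mathcal A_0$ is the constant $W^\alpha$. More generally, let $c\in H^1(\hat L_0)\otimes\mathfrak n$ be represented by an invariant form. Integration over the positions of the inputs gives
\begin{equation}\label{eq:MC}
\sum_k\m_k(c,\dots,c)=\sum_\beta n_\beta\,e^{\langle c,\partial\beta\rangle}z^\beta .
\end{equation}

\section{Disc counts in the toric model}\label{s:count}

The variety $V$ is the product of a semi-projective toric variety and a complex torus. For $s=0$ the torus factor splits off and carries only constant discs. So from now on we assume that $V$, and hence $Z$, is semi-projective.

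For $\beta\in Q$, the boundary $\partial\beta$ is a cocharacter of $\TT$ in the support of the fan of $Z$. Let $\bar\beta\in\Gamma_+$ be the unique class with the same boundary whose coordinates are nonnegative and supported on a cone. For $F=\sum z^dF^{(d)}$ define
\begin{equation}\label{eq:FT}
\FT(F)=\sum_{\beta\in Q}z^\beta\,\frac{(H\cdot\bar\beta)!\,\hbar^{H\cdot\bar\beta}}{\prod_j\bar\beta_j!\,\hbar^{\bar\beta_j}}\;F^{(\beta-\bar\beta)}\Big|_{D_j=\bar\beta_j\hbar}.
\end{equation}
The substitution respects the Stanley--Reisner relations. It makes sense when the denominators of $F$ are products of $\hbar$ and of factors $D_j+l\hbar$ with $l>0$. This holds for $I^\TT$. It also holds for $J$, which by Lemma \ref{l:cone} is obtained from $I^\TT$ by the equivariant version of \eqref{eq:Phi}.

\begin{proposition}\label{p:key}
$W^\alpha=\lim_{\hbar\to0}\hbar\log\FT(J)$, coefficient by coefficient.
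\end{proposition}

The proof computes one integral over a space of parametrized discs in two ways.

\subsection{Parametrized discs}
We treat finitely many classes at a time. Let $B=\mathbb{CP}^N$ with $N$ large, and let $\ell\to B$ be the hyperplane bundle, with a unitary connection whose Chern form is $\hbar$. Consider stable discs in $(Z,\hat L_0)$ of class $\beta$ with one component identified with the unit disc in a fiber of $\ell$. The torus $\TT$ acts freely on this space. Let $\G(\beta)\to B$ be the quotient, twisted by $\E$ as in Lemma \ref{l:twist}; no normalization of $R^\varphi$ is needed on the parametrized component. Its faces are
\[
\G_1(\beta')\times\bar\M(\beta''),\qquad\beta'+\beta''=\beta,\quad\beta''\ne0,
\]
where $\G_1$ carries one boundary input. Projecting this input to the parametrized component gives a unit section $\nu$ of $\ell$ over $\G_1(\beta')$.

We choose Kuranishi structures and perturbations inductively as in (K1) and (K2), submersive over $B$. On each face they are the product of the data already fixed on $\bar\M(\beta'')$ and the pullback of the data on $\G(\beta')$. No invariance under rotation of the disc is required. Since $\G_1(\beta')\to\G(\beta')$ has one-dimensional fibers,
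\begin{equation}\label{eq:vanish}
\text{forms pulled back from $\G(\beta')$ integrate to zero over the face.}
\end{equation}

Fix an ample divisor $\sum k_jD_j$ with all $k_j$ positive integers, and put $K=K(\beta)=\sum k_j\beta_j$. A stable disc determines $K$ points $a$ of the closed parametrized disc, with multiplicity. These are the intersections of the parametrized component with the divisor, together with the attaching point of each bubble tree, counted $K(\text{tree})$ times. By the argument principle they vary continuously. The coefficients of the polynomial
\[
P_\beta(x)=\prod_a\bigl(a-(1-|a|)x\bigr)
\]
form a nowhere vanishing section of $\ell^K\oplus\dots\oplus\ell\oplus\C$. On a face,
\begin{equation}\label{eq:P}
P_\beta=\nu^{K(\beta'')}P_{\beta'} .
\end{equation}
These conditions agree at the corners. By (K2) we may therefore replace the $P_\beta$ by smooth sections over the charts, uniformly close to them on the zero sets, which still satisfy \eqref{eq:P}.

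Let $\pi_\beta:\G(\beta)\to\PP(\ell^K\oplus\dots\oplus\C)$ be the induced map, and let $\xi$ be the Chern form of $\O(1)$. On a face, $\pi_\beta$ factors through $\G(\beta')$. By \eqref{eq:vanish} and Stokes' formula, for a closed form $\gamma$ on the projective bundle,
\[
\langle\gamma\rangle_\beta=\int_{\G(\beta)/B}\pi_\beta^*\gamma\ \in\ H^*(B)=\R[\hbar]/\hbar^{N+1}
\]
is well defined and depends only on the class of $\gamma$. We shall evaluate it on
\[
\Delta=\prod_{l=1}^K(\xi+l\hbar),
\]
which is Poincar\'e dual to the section $\PP(\C)$, where all the points $a$ are $0$.

\subsection{The contribution of the boundary}
Put $C=\sum z^\beta\langle1\rangle_\beta$. Its coefficients are monomials in $\hbar$, which we lift to $\R[\hbar]$. Its constant term is $1$, since $\G(0)=B$.

\begin{lemma}\label{l:stokes}
$\langle\Delta\rangle_\beta$ is $K!\,\hbar^K$ times the coefficient of $z^\beta$ in $Ce^{W^\alpha/\hbar}$.
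\end{lemma}
\begin{proof}
The section $P_\beta/|P_\beta|$ trivializes $\pi_\beta^*\O(-1)$. Let $\vartheta_\beta$ be the pullback under it of the angular form, normalized to have integral $1$ on the circles. Then $d\vartheta_\beta=\pi_\beta^*\xi$. Similarly $\nu$ gives a form $\Theta$ with $d\Theta=-\hbar$, whose integral over the fibers of $\G_1(\beta')\to\G(\beta')$ is $1$. By \eqref{eq:P}, on a face we have
\[
\vartheta_\beta=\vartheta_{\beta'}+K(\beta'')\,\Theta .
\]
Apply Stokes' formula to $\vartheta_\beta\wedge g(d\vartheta_\beta)$, where $g$ is a polynomial. The boundary term containing $\vartheta_{\beta'}$ vanishes by \eqref{eq:vanish}, and we get
\begin{equation}\label{eq:rec}
\langle\xi\,g(\xi)\rangle_\beta=\sum_{\beta'+\beta''=\beta}K(\beta'')\,n_{\beta''}\,\bigl\langle g(\xi-K(\beta'')\hbar)\bigr\rangle_{\beta'} .
\end{equation}
The orientation sign of a face does not depend on the classes, since all Maslov indices are even. It is fixed by the basic class of weight $w_0$, for which $n_\beta=1$ and $\G(\beta)$ is the disc bundle of $\ell$.

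Let $G(\rho)=\sum z^\beta\langle e^{\rho\xi}\rangle_\beta$. Equation \eqref{eq:rec} says that $\partial_\rho G=G\cdot\sum K(\beta)n_\beta z^\beta e^{-\rho K(\beta)\hbar}$. Hence
\[
G(\rho)=C\exp\Bigl(\sum_\beta n_\beta z^\beta\,\frac{1-e^{-\rho K(\beta)\hbar}}{\hbar}\Bigr).
\]
The right side makes sense over $\R[\hbar]$. Its coefficient of $z^\beta$ is a combination of the functions $e^{-l\hbar\rho}$ for $0\le l\le K$, and the term $l=0$ is the coefficient of $z^\beta$ in $Ce^{W^\alpha/\hbar}$. Now apply $\prod_{l=1}^K(\partial_\rho+l\hbar)$ and set $\rho=0$. For $N\ge K-m(\beta)$ the truncation in $\hbar$ loses nothing.
\end{proof}

\subsection{The contribution of the center}
\begin{lemma}\label{l:center}
$\langle\Delta\rangle_\beta$ is $K!\,\hbar^K$ times the coefficient of $z^\beta$ in $\FT(J)$.
\end{lemma}
\begin{proof}
Represent $\Delta$ by a Thom form of $\PP(\C)$. Its pullback has compact support away from the boundary, even in the untwisted moduli space. So we are evaluating an ordinary virtual class. We may drop the section of $\E$, insert $e(\E)$, and use any Kuranishi structure.

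Let $\mathcal Y\to B$ be the locus in the untwisted space where all the points $a$ are $0$. On it there are no disc bubbles, and the parametrized component meets the toric divisors only at the origin. By the classification of discs \cite{CO}, this component is $x\mapsto\gamma(x)\cdot p$, where $\gamma=\partial\beta$ and $p\in\hat L_0$. Its class is $\bar\beta$. We use $\TT$ to fix $p$, and write $p_0$ for the image of the origin. The rest of the curve is a stable map of class $d=\beta-\bar\beta$ attached at the origin. Assume $d\ne0$. Then $\mathcal Y$ is the bundle associated with the circle bundle of $\ell$ and the space
\[
M=\ev^{-1}(p_0)\subset\overline\M_{0,1}(Z,d),
\]
on which the circle acts through $\gamma$.

The parametrized component is regular \cite{CO}, so near $\mathcal Y$ we may take obstruction spaces supported on the spheres. The charts for $\mathcal Y$ are then submanifolds of the ambient charts, with the same obstruction bundles. Their normal bundle $\mathcal N$ has three parts:
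\begin{itemize}
\item the elementary symmetric functions of the $\bar\beta_j$ points where the disc meets $D_j$, which lie in $\ell,\ell^2,\dots,\ell^{\bar\beta_j}$;
\item the position of the node, which lies in $\ell$;
\item the smoothing of the node.
\end{itemize}
Also, $\E|_{\mathcal Y}$ contains $F_d$. The quotient has basis $x^{-l}\,(\mathbf x^\alpha\circ u)$ for $1\le l\le H\cdot\bar\beta$, with weights $l$. Therefore
\[
e(\mathcal N)=\hbar(\hbar-\psi)\prod_j\bar\beta_j!\,\hbar^{\bar\beta_j},\qquad
e(\E)=e(F_d)\,(H\cdot\bar\beta)!\,\hbar^{H\cdot\bar\beta}.
\]

Cutting the ambient virtual class by the Thom class of $\PP(\C)$ gives a class $\kappa\in H_*(\mathcal Y)$, and $\langle\Delta\rangle_\beta$ is the image of $e(\E)\cap\kappa$ in $B$. Cut the ambient class both by this Thom class and by that of $\mathcal N$. Comparing the two orders gives
\begin{equation}\label{eq:excess}
e(\mathcal N)\cap\kappa=K!\,\hbar^K\cap[\mathcal Y]^{vir}.
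\end{equation}

All weights of $\gamma$ on $T_{p_0}Z$ are nonnegative. Hence, at a fixed point of $M$, so is the weight of the tangent line at the marked point. Thus $e(\mathcal N)$ has nonzero weight on each fixed component. By the localization theorem for the circle action on $M$, it divides a power of $\hbar$ in $H^*_{S^1}(M)$. This power does not depend on $N$. For $N$ large, \eqref{eq:excess} therefore gives
\[
\langle\Delta\rangle_\beta=K!\,\hbar^K\,\frac{(H\cdot\bar\beta)!\,\hbar^{H\cdot\bar\beta}}{\prod_j\bar\beta_j!\,\hbar^{\bar\beta_j}}\int_{[M]^{vir}}\frac{e(F_d)}{\hbar(\hbar-\psi)},
\]
where the integral is circle-equivariant.

This is an integral over closed curves, so it may be computed with the algebraic virtual class \cite{LT}. The closure of the orbit of $p_0$ under the complex torus is connected and fixed pointwise by $\gamma$. So the integral does not change when we move $p_0$ to a $\TT$-fixed point $o$ of that closure. It is then the specialization along $\gamma$ of the $\TT$-equivariant integral $J^{(d)}|_o$. This specialization sends $D_j$ to $\bar\beta_j\hbar$, as in \eqref{eq:FT}. If $d=0$, then $M$ is a point, there is no node, and the integral is replaced by $J^{(0)}=1$.
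\end{proof}

\begin{proof}[Proof of Proposition \ref{p:key}]
By the two lemmas, $\FT(J)=Ce^{W^\alpha/\hbar}$ up to any given order. The coefficients of $\log C$ are polynomials in $\hbar$, so $\hbar\log C\to0$.
\end{proof}

\section{Proofs of the main theorems}\label{s:proof}

By \eqref{eq:FT}, the transform commutes with multiplication by $z^d$, and
\begin{equation}\label{eq:inter}
\FT\circ\nabla_j=\hbar\theta_j\circ\FT .
\end{equation}

\begin{lemma}\label{l:FI}
$\FT(I^\TT)=e^{W_0/\hbar}$.
\end{lemma}
\begin{proof}
After the substitution the products telescope. The coefficient of $z^\beta$ vanishes unless $\beta\in\Gamma_+$. For $\beta\in\Gamma_+$, the class $\beta-\bar\beta$ lies in the Mori cone, by convexity of the support functions of nef divisors. The coefficient is then
\[
\frac{(H\cdot\beta)!\,\hbar^{H\cdot\beta}}{\prod_j\beta_j!\,\hbar^{\beta_j}}=\binom{\sum a_i\beta_i}{\beta_e}\prod_{i=0}^r\frac1{\beta_i!\,\hbar^{\beta_i}} .
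\]
By \eqref{eq:wi} and \eqref{eq:weight}, the sum over $\beta_e$ gives $\prod_{i=0}^rw_i^{\beta_i}/(\beta_i!\,\hbar^{\beta_i})$.
\end{proof}

\begin{lemma}\label{l:HJ}
Let $\Phi$ be admissible. Suppose $\FT(F)=e^{U/\hbar}$, where $U\in\R[\hbar][[Q]]$ has no constant term. Then $\FT(e^{\rho\Phi/\hbar}F)=e^{U_\rho/\hbar}$ with $U_\rho\in\R[\rho,\hbar][[Q]]$. At $\hbar=0$ we have $\partial_\rho U_\rho=\sum z^d\Phi_d(\theta U_\rho,0)$.
\end{lemma}
\begin{proof}
By \eqref{eq:inter}, $\partial_\rho U_\rho=\sum_{d\neq0}z^d\,\Phi_d(\theta U_\rho+\hbar\theta,\hbar)\cdot1$. This determines $U_\rho$ order by order, and introduces no negative powers of $\hbar$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\lambda_1,\dots,\lambda_{n+2}$ be a basis of $H^2_\TT(pt)=H^1(\hat L_0)$. By \eqref{eq:Phi}, the series $e^{\Phi/\hbar}I^\TT$ is $1+O(\hbar^{-2})$ modulo the $\lambda_l$. Run the recursion again on this series, equivariantly. The $\lambda_l$ commute with all our operators, so every term to be removed lies in the ideal they generate. We obtain admissible operators $\Psi_l$ of degree $0$ such that, with $\Psi=\sum\lambda_l\Psi_l$,
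\[
e^{\Psi/\hbar}e^{\Phi/\hbar}I^\TT=1+O(\hbar^{-2}).
\]
Each $\lambda_l$ is a linear combination of the $\nabla_j$. So $\Psi$ is admissible, and by Lemma \ref{l:cone} this series is $J$. Under $\FT$, multiplication by $\lambda_l$ becomes $\hbar\partial_l$, where $\partial_lz^\beta=\langle\lambda_l,\partial\beta\rangle z^\beta$.

Apply Lemma \ref{l:FI}, then Lemma \ref{l:HJ} twice, and finally Proposition \ref{p:key}. The first flow is \eqref{eq:HJ}, and takes $W_0$ to $W$. The second is a path $W'_\rho$ from $W$ to $W^\alpha$ satisfying
\[
\partial_\rho W'_\rho=\sum_lh_{l,\rho}\,\partial_lW'_\rho,\qquad h_{l,\rho}=\Psi_l(\theta W'_\rho,0)\in\mathfrak n .
\]
For $c\in H^1(\hat L_0)\otimes\mathfrak n$, let $\phi_c$ be the substitution $z^\beta\mapsto e^{\langle c,\partial\beta\rangle}z^\beta$. Solve $\partial_\rho c=-\sum_l\phi_c(h_{l,\rho})\lambda_l$ order by order, with $c(0)=0$. By the chain rule, $\phi_{c(\rho)}(W'_\rho)$ is constant. Hence $\phi_{c(1)}(W^\alpha)=W$.

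By \eqref{eq:MC}, $c(1)$ is a weak bounding cochain of $\mathcal A_0$ with potential $W$. Unital $A_\infty$-homomorphisms carry weak bounding cochains to weak bounding cochains with the same potential. We apply the isomorphism $\mathcal A_0\to\mathcal A_1$ and then Proposition \ref{p:restrict}. This gives a cochain $b=\sum_{\beta\in Q\setminus0}b_\beta z^\beta$ on $L$ with potential $W$, where $\deg b_\beta=1-2m(\beta)$. The substitution \eqref{eq:weight} yields $b(\nabla)$.

Finally, assume \eqref{eq:pos}. Then $m>0$ on $Q\setminus0$, so $b=0$. In general, the coefficient of $z^d$ in $I^\TT$ is
\begin{equation}\label{eq:order}
O(\hbar^{-m(d)-k}),\qquad k=\#\{j\mid d_j<0\}.
\end{equation}
If $k=0$ and $d\ne0$, then $d_0=-d_e=0$, and the relation $\sum d_i\sigma_i=0$ forces $m(d)\ge2$. So \eqref{eq:pos} implies $I=1+O(\hbar^{-2})$. Thus $\Phi=0$ and $W=W_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CY}]
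Now $m\ge0$ on $Q$, and $m>0$ on $\Gamma_+\setminus0$. Any nonconstant stable disc has a nonconstant component meeting $\hat L_s$. For a twisted disc, the class of this component lies in $\Gamma_+\setminus0$. So all nonconstant twisted discs have $m>0$, for every $s$. The spaces with $m=1$ therefore have no boundary, and their counts are independent of $s$ and of all choices. By Proposition \ref{p:restrict}, the potential of $(L,\nabla)$ is $W^\alpha$. The charts are still glued as in $Y^0$, by \cite[Remark 6.3]{AAK}.

By \eqref{eq:order}, the only terms of $I^\TT-1$ which are not $O(\hbar^{-2})$ have $m(d)=0$ and $k=1$. They do not involve $t$, so $d_h=0$ and $d_e=H\cdot d\ge0$. Their leading coefficients give
\[
I^\TT=1-\hbar^{-1}\sum_{i=0}^rg_i(q)D_i+O(\hbar^{-2}).
\]
By \eqref{eq:cone} and the divisor equation, $J(z)=e^{\sum g_i(\check q)D_i/\hbar}I^\TT(\check z)$, where $\check z^d=z^de^{\sum d_ig_i(\check q)}$. So $\FT(J)$ is obtained from $\FT(I^\TT)$ by multiplying the term $z^\beta$ by $e^{\sum\beta_ig_i(\check q)}$. This replaces $w_i$ by $e^{g_i(\check q)}w_i$. We conclude by Lemma \ref{l:FI} and Proposition \ref{p:key}.
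\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Repeat Section \ref{s:count} with $Z=V$, omitting $\E$ and all factors involving $H$. Here $\Gamma$ is the group of all disc classes, and $m$ is half the Maslov index. Proposition \ref{p:key} and Lemmas \ref{l:FI} and \ref{l:HJ} hold with the same proofs. Since $\Phi$ is now defined equivariantly, $e^{\Phi/\hbar}I^\TT=J$ by Lemma \ref{l:cone}, and no second flow is needed.
\end{proof}

\section{Examples}\label{s:examples}

\subsection{Calabi--Yau hypersurfaces}
Let $H\subset\mathbb{CP}^n$ have degree $n+1$. In Theorem \ref{thm:CY} only $g_0$ is nonzero. The coefficient of $w_0$ is $1-2q+5q^2+\cdots$ for the cubic curve, and $1-24q+8748q^2+\cdots$ for the quintic threefold.

\subsection{Hypersurfaces of general type}
Let $H\subset\mathbb{CP}^n$ have degree $n+2$. Put $c=(-1)^{n+1}(n+1)!$ and $\chi=\sum_{l=1}^{n+1}1/l$. The coefficients of $t$, $q$ and $qt$ in \eqref{eq:I} are
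\[
\frac{-D_0}{\hbar(D_0+\hbar)},\qquad
D_0\prod_{l=1}^{n+1}\frac{D_0-l\hbar}{D_l+\hbar},\qquad
-\frac{n+2}{n+1}\,\frac{cD_0}{\hbar}+O(\hbar^{-2}).
\]
Hence we can take
\[
\Phi_{1,0}=cD_0(\chi D_0+D_1+\dots+D_{n+1}-\hbar),\qquad
\Phi_{1,1}=c\bigl(\chi+\tfrac1{n+1}\bigr)D_0,
\]
and we obtain
\[
W=W_0+c\,q\,w_0\Bigl(\chi w_0+w_1+\dots+w_{n+1}+\bigl(\chi+\tfrac1{n+1}\bigr)t\Bigr)+O(q^2).
\]

The case $n=1$, where $H$ consists of three points, gives a consistency check. The correction is $qw_0(3w_0+2w_1+2w_2+4t)$. The function $W_0$ has three critical points at which $(w_0,w_1,w_2)=(-t,0,0)$. Modulo $q^2$, their critical value becomes $-t-qt^2=-T^\epsilon-T^{a-\epsilon}$, where $a$ is the area of $\mathbb{CP}^1$. This is the critical value for the toric blowup of $\mathbb{CP}^1\times\C$ at one point, as one expects after moving the three points into distinct fibers.

\subsection{The third Hirzebruch surface}
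Let $q$ be the weight of the $(-3)$-curve. Let $w_0$ and $w_3$ correspond to the negative and positive sections, and $w_1,w_2$ to the fibers. Theorem \ref{thm:toric} gives
\[
w_0+w_1+w_2+w_3+qw_0(3w_0+2w_1+2w_2-w_3)+O(q^2).
\]
Auroux \cite{Au09} found the correction $qw_0(2w_0+w_1)$ by deforming the complex structure. Modulo $q^2$, his potential becomes ours under the change of coordinates $(w_0,w_1)\mapsto(1+qw_0)(w_0,w_1)$.

\begin{thebibliography}{99}
\bibitem{AAK} M. Abouzaid, D. Auroux, L. Katzarkov, {\em Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).
\bibitem{Au09} D. Auroux, {\em Special Lagrangian fibrations, wall-crossing, and mirror symmetry}, arXiv:0902.1595.
\bibitem{Au23} D. Auroux, {\em Holomorphic discs of negative Maslov index and extended deformations in mirror symmetry}, arXiv:2309.13010.
\bibitem{BGL} P. Berglund, T. Gr\"afnitz, M. Lathwood, {\em Gromov--Witten invariants and mirror symmetry for non-Fano varieties via tropical disks}, arXiv:2404.16782.
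\bibitem{CLLT} K. Chan, S.-C. Lau, N. C. Leung, H.-H. Tseng, {\em Open Gromov--Witten invariants, mirror maps, and Seidel representations for toric manifolds}, Duke Math. J. 166 (2017).
\bibitem{CO} C.-H. Cho, Y.-G. Oh, {\em Floer cohomology and disc instantons of Lagrangian torus fibers in Fano toric manifolds}, Asian J. Math. 10 (2006).
\bibitem{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, {\em A mirror theorem for toric stacks}, Compos. Math. 151 (2015).
\bibitem{CG} T. Coates, A. Givental, {\em Quantum Riemann--Roch, Lefschetz and Serre}, Ann. of Math. 165 (2007).
\bibitem{Fu} K. Fukaya, {\em Cyclic symmetry and adic convergence in Lagrangian Floer theory}, Kyoto J. Math. 50 (2010).
\bibitem{FOOObook} K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, {\em Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/IP, 2009.
\bibitem{FOOOtoric} \bysame, {\em Lagrangian Floer theory on compact toric manifolds I}, Duke Math. J. 151 (2010).
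\bibitem{FOOOmirror} \bysame, {\em Lagrangian Floer theory and mirror symmetry on compact toric manifolds}, Ast\'erisque 376 (2016).
\bibitem{FOOOconstr} \bysame, {\em Construction of Kuranishi structures on the moduli spaces of pseudo holomorphic disks}, I, Surv. Differ. Geom. 22 (2018); II, Adv. Math. 442 (2024).
\bibitem{FOOOkur} \bysame, {\em Kuranishi structures and virtual fundamental chains}, Springer, 2020.
\bibitem{Gi} A. Givental, {\em A mirror theorem for toric complete intersections}, Progr. Math. 160 (1998).
\bibitem{GI} E. Gonz\'alez, H. Iritani, {\em Seidel elements and potential functions of holomorphic disc counting}, arXiv:1301.5454.
\bibitem{Ir} H. Iritani, {\em Fourier analysis of equivariant quantum cohomology}, arXiv:2501.18849.
\bibitem{Jing} H. Jing, {\em On SYZ mirrors of Hirzebruch surfaces}, arXiv:2504.01889.
\bibitem{LT} J. Li, G. Tian, {\em Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).
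\bibitem{NNU} T. Nishinou, Y. Nohara, K. Ueda, {\em Potential functions via toric degenerations}, arXiv:0812.0066.
\end{thebibliography}
\end{document}
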